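# The singularity probability of dense random regular digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a uniformly random $n\times n$ matrix with entries in $\{0,1\}$ in which every row and every column sums to $d$, where $n/6\le d\le 5n/6$. We prove that
$$
\mathbb P\{A\text{ is singular}\}=(\kappa+o(1))\,n^2\binom nd^{-1},
$$
where $\kappa=e^{-1}$ if $d\ne n/2$ and $\kappa=e+e^{-1}$ if $d=n/2$. All but an exponentially small proportion of the singular matrices have two equal or complementary rows or columns. The previous bound, due to Jain, Sah and Sawhney, was $2e^{-cn}$ for a small constant $c$.

Each row of $A$ is determined by the others, so it cannot be exposed last. We instead resample a block of rows and count kernel vectors modulo a large prime power. To pass the resulting bound $e^{o(n)}\binom nd^{-1}$, we compare the heights of the left and right kernel vectors.

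## 1 Introduction

A matrix is singular whenever two of its rows coincide. A guiding belief in combinatorial random matrix theory is that local coincidences of this kind account for almost all singular matrices. To confirm this in a given model, one must find the singularity probability up to a factor $1+o(1)$. We do so for dense random regular digraphs, a model in which no two entries are independent.

### 1.1 Random matrices with independent entries

Komlós [11] showed that a random Bernoulli matrix is invertible with probability tending to one. Kahn, Komlós and Szemerédi [9] made the failure probability exponentially small, and Rudelson and Vershynin [17] proved the corresponding estimate for the smallest singular value. Tikhomirov [19] found the exponential rate $(1/2+o(1))^n$ for sign matrices. Exact asymptotics were obtained by Jain, Sah and Sawhney [7] for non-uniform laws of finite support. The uniform laws were settled recently by Hu, Song and Wu [5], who proved the formula $(2+o(1))n^22^{-n}$ for sign matrices.

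### 1.2 Random matrices with dependent entries

Let $\mathcal M_{n,d}$ be the set of $n\times n$ matrices with entries in $\{0,1\}$ and all row and column sums equal to $d$. A uniformly random $A\in\mathcal M_{n,d}$ is the adjacency matrix of a random $d$-regular digraph with loops allowed.

As a step towards such models, Nguyen [15] dropped the column constraints and studied matrices with independent rows of sum $n/2$. His bound was improved by Ferber, Jain, Luh and Samotij [4]. Tran [20] proved the first exponential bound, by means of his combinatorial least common denominator, and the exponential rate was then found in [7].

For $A$ itself, invertibility with high probability was proved, in different ranges of $d$, by Cook [3], by Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef [13], by Huang [6] and by Mészáros [14]. Building on Tran's invariant, Jain, Sah and Sawhney [8] confirmed Cook's conjecture that
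$$
\mathbb P\{A\text{ is singular}\}\le 2e^{-c_\lambda n}\qquad\text{when }\min(d,n-d)\ge\lambda n .
$$
Liang, Yu and Yu [12] extended this to larger coranks; see [18] for undirected graphs. These bounds do not identify the cause of singularity.

Call two rows, or two columns, *complementary* if their sum is the all-ones vector $\mathbf 1$. This requires $d=n/2$. Since the rows of $A$ add up to $d\mathbf 1$, a complementary pair makes $A$ singular. Let $\mathcal D$ be the event that two rows or two columns of $A$ are equal or complementary. Our main result is as follows.

**Theorem 1.1.** *There is an absolute constant $c>0$ such that, for all large $n$ and all $n/6\le d\le 5n/6$,*
$$
\mathbb P\{A\text{ is singular and }\mathcal D\text{ does not occur}\}\le e^{-cn}\binom nd^{-1}.
$$
*Consequently, uniformly in this range,*
$$
\mathbb P\{A\text{ is singular}\}=(\kappa+o(1))\,n^2\binom nd^{-1},\qquad
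\kappa=\begin{cases}e^{-1},&d\neq n/2,\\ e+e^{-1},&d=n/2.\end{cases}
$$

**Remark.** (1) For $d=n/2$ the probability is $(\sqrt{2\pi}\cosh 1+o(1))\,n^{5/2}2^{-n}$.

(2) The restriction $1/6\le d/n\le 5/6$ is used only in inequality (2.5). For the other fixed densities we do not obtain an asymptotic formula, only the upper bound $e^{o(n)}\binom nd^{-1}$.

### 1.3 The main tools

Fix $\lambda\in(0,1/2]$ and assume that $p:=d/n\in[\lambda,1-\lambda]$. Put
$$
N=\binom nd,\qquad H(p)=-p\log p-(1-p)\log(1-p),\qquad r=2\lfloor n/\log^2n\rfloor .
$$
Fix a prime $\ell\in[\log n,3\log n]$ that does not divide $d$. One exists because the primes in this interval have product $n^{2+o(1)}$. A vector over $\mathbb Z$ or $\mathbb Z/\ell^j$ is *$m$-spread* if no residue class modulo $\ell$ contains more than $n-m$ of its coordinates. We say *spread* for $r$-spread.

A *block* is a $k\times n$ matrix with entries in $\{0,1\}$ and row sums $d$. Let $\mathcal R_s$ be the set of blocks with vector of column sums $s$. Given the other rows, any $k$ rows of $A$ are uniformly distributed on some $\mathcal R_s$.

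Let $\xi\in\{0,1\}^k$ have independent $\mathrm{Ber}(p)$ coordinates, and let $|\xi|$ be their sum. A block is *$\eta$-typical* if each $x\in\{0,1\}^k$ occurs among its columns with frequency within $\eta$ of $\mathbb P\{\xi=x\}$. With $\mathrm H$ denoting Shannon entropy, set
$$
\alpha_k=\frac{\mathrm H(\xi\mid|\xi|)}{k-1}.
$$
Then
$$
H(p)-\frac{\log(k+1)}{k-1}\le\alpha_k\le H(p),\qquad 2\alpha_3=3p(1-p)\log 3. \tag{1.1}
$$

**Definition 1.2 (Generic vectors).** Given $k,\varepsilon,\eta$, let $Q$ be the largest power of $\ell$ not exceeding $e^{(\alpha_k-\varepsilon)n}$. A vector $v\in(\mathbb Z/Q)^n$ is *generic* if, for every $s$,
$$
\#\{R\in\mathcal R_s:\ R\text{ is }\eta\text{-typical and }Rv\equiv0\bmod Q\}\le e^{2\varepsilon n}Q^{-(k-1)}|\mathcal R_s| .
$$

**Theorem 1.3 (Kernel vectors are generic).** *Let $k\ge2$, and let $\varepsilon>0$ be small enough in terms of $k$ and $\lambda$. There are $\eta,c>0$ such that, for large $n$, the following holds with probability at least $1-n^{-cn}$: every spread $v\in(\mathbb Z/Q)^n$ with $Av\equiv0\bmod Q$ is generic.*

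The proof is an $\ell$-adic form of Tikhomirov's inversion of randomness [19]. Reduction modulo $\ell^j$ takes the place of nets, and one moment computation takes the place of his averaging argument. Kernel vectors of regular matrices were counted modulo primes in [6, 14]. Here the modulus is exponentially large.

For large $k$, Theorem 1.3 bounds the singularity probability by $e^{o(n)}/N$, which is not enough for Theorem 1.1. Our second tool is a comparison of heights. Suppose that $A$ has rank $n-1$, with primitive integer left and right kernel vectors $u$ and $v$. After transposing, we may assume that $\|v\|_\infty\le\|u\|_\infty$. We show that $v$ is then almost a shortest vector of a rank-two lattice defined by all but three rows. So $v$ is essentially known before these three rows are exposed, and their whole entropy $2\alpha_3n$ can be used. This exceeds $\log N$ in the stated range.

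Heights of kernel vectors are a classical device for counting singular integer matrices of fixed dimension [10]. Lattice heights also play a central part, in a different way, in the recent determination of the singularity rate of symmetric sign matrices [16].

### 1.4 Organization and notation

In Section 2 we deduce Theorem 1.1 from Theorem 1.3, which is proved in Section 3. Section 4 contains open problems.

The rows of $A$ are $R_1,\dots,R_n$. Since $A^{\mathsf T}$ has the same law as $A$, statements about rows also hold for columns. Rank is taken over $\mathbb Q$ unless another field is named. Constants $c,C>0$ and implied constants may depend on $\lambda$ and on other fixed parameters, and $n$ is always large.

Let $\mu$ be the uniform measure on the $N$ vectors in $\{0,1\}^n$ with $d$ ones. As $d$ is the mode of $\mathrm{Bin}(n,p)$,
$$
\frac{e^{H(p)n}}{n+1}\le N\le e^{H(p)n},\qquad \mu\le(n+1)\,\mathrm{Ber}(p)^{\otimes n}. \tag{1.2}
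$$

## 2 Singularity of random regular matrices

We first compute $\mathbb P(\mathcal D)$ and dispose of almost-constant kernel vectors. We then use Theorem 1.3 to show that a singular matrix is very unlikely to have any further rare property (Proposition 2.6). One such property, treated in Section 2.4, would obstruct the height argument of Section 2.5.

### 2.1 Preliminary estimates

The first estimate is standard.

**Lemma 2.1 (Littlewood–Offord modulo $q$).** *Let $t_1,\dots,t_h$ be units modulo $q$. Let $\zeta_1,\dots,\zeta_h$ be independent Bernoulli variables with parameters in $[\delta,1-\delta]$. Then $\sum t_j\zeta_j$ takes each value modulo $q$ with probability at most $1/q+C_\delta/\sqrt h$.*

*Proof.* Write $\|y\|$ for the distance from $y$ to $\mathbb Z$. We have $|\mathbb E\exp(2\pi iy\zeta_j)|\le\exp(-c_\delta\|y\|^2)$. By Fourier inversion and Hölder's inequality, the probability is at most $q^{-1}\sum_{y\bmod q}\exp(-c_\delta h\|y/q\|^2)$. ∎

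We use the following special case of the enumeration theorem of Canfield, Greenhill and McKay, which was also applied to this model in [8].

**Theorem 2.2 ([2, Theorem 1]).** *Fix $K$, and let $n/2\le a,b\le n$. Let $s_1,\dots,s_a$ and $t_1,\dots,t_b$ be integers with the same sum $S$, such that $|s_i-pb|\le K$ and $|t_j-pa|\le K$. The number of $a\times b$ matrices with entries in $\{0,1\}$ and these row and column sums is*
$$
(e^{-1/2}+o(1))\binom{ab}{S}^{-1}\prod_i\binom b{s_i}\prod_j\binom a{t_j}.
$$

**Lemma 2.3 (Prescribed rows and columns).**

*(a) $|\mathcal M_{n,d}|\ge e^{-O(n)}n^{-n/2}N^n$.*

*(b) For $1\le m\le n/2$, any $m$ given rows of $A$ take prescribed values with probability at most $e^{O(m)}N^{-m}$.*

*(c) Two given rows and two given columns take prescribed values with probability $O(N^{-4})$.*

*(d) $\mathbb P(\mathcal D)=(\kappa+o(1))n^2/N$.*

*Proof.* Put $\mathrm b(h,x)=\binom hxp^x(1-p)^{h-x}$. If $h\ge n/2$ and $|x-ph|=O(1)$, Stirling's formula gives
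$$
\mathrm b(h,x)=(1+O(1/n))(2\pi hp(1-p))^{-1/2}.
$$
Together with Theorem 2.2, this gives (a).

Prescribe $m$ rows, and let $t_1,\dots,t_n$ be the column sums required of the other rows. If $t_j=p(n-m)+O(1)$ for all $j$, the prescribed values have probability
$$
(1+o(1))\sqrt{1-m/n}\;N^{-m}\prod_{j=1}^n\frac{\mathrm b(n-m,t_j)}{\mathrm b(n,d)}\le e^{O(m)}N^{-m}. \tag{2.1}
$$
For general $t$, replacing $(t_i,t_j)$ by $(t_i-1,t_j+1)$ when $t_i\ge t_j+2$ does not decrease the number of completions. Indeed, once the other columns and the entrywise sum of these two are fixed, the count is a binomial coefficient, and the replacement moves it towards the middle. Thus (b) follows from the balanced case.

For (c), weight matrices by their probability under independent $\mathrm{Ber}(p)$ entries. By Theorem 2.2, the $(n-2)\times(n-2)$ completions have total weight $O(n)(2\pi np(1-p))^{-(n-2)}$, and $\mathcal M_{n,d}$ has weight $\Theta(n)(2\pi np(1-p))^{-n}$. The prescribed entries have weight $O((p^d(1-p)^{n-d})^4)=O(n^{-2}N^{-4})$. This gives (c).

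For (d), take $m=2$ in (2.1). For $t_j=d-2$, $d$ and $d-1$, the ratio $\mathrm b(n-2,t_j)/\mathrm b(n,d)$ equals, respectively,
$$
\frac{1-1/d}{1-1/n},\qquad\frac{1-1/(n-d)}{1-1/n},\qquad\frac1{1-1/n}.
$$
Hence $\mathbb P\{R_1=R_2\}=(e^{-1}+o(1))/N$. If $d=n/2$, then also $\mathbb P\{R_1+R_2=\mathbf 1\}=(e+o(1))/N$. There are $2\binom n2$ pairs of rows or columns. By (b) and (c), any two of the events that make up $\mathcal D$ occur together with probability $O(N^{-2})$. Bonferroni's inequalities give (d). ∎

### 2.2 Almost-constant vectors

Let $\mathcal G$ be the event that every nonzero vector in the left or right kernel of $A$ over $\mathbb F_\ell$ is $2r$-spread.

**Lemma 2.4 (Almost-constant vectors).** $\mathbb P(\mathcal G^c\setminus\mathcal D)\le e^{-cn}/N$.

*Proof.* By symmetry it suffices to treat the right kernel. Suppose that $Av=0$ over $\mathbb F_\ell$, where $v\neq0$ is not $2r$-spread. Subtracting a constant vector gives a vector $w$ with support $S$ of size less than $2r$, such that $Aw=a\mathbf 1$ for some $a\in\mathbb F_\ell$. Since $\ell\nmid d$, we have $w\ne0$. No column of $A$ is constant, so $|S|\ne1$. If $|S|=2$, then in each row either of the two entries determines the other, and $\mathcal D$ occurs.

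Now fix $w$ and $a$ with $|S|\ge3$, and pick $j_0\in S$. By Lemma 2.3(b), at a cost of $e^{O(r)}$ we may take the columns in $S$ to be independent with law $\mu$. Column $j_0$ is determined by the others, which contributes a factor $1/N$. The others must satisfy
$$
\sum_{j\in S\setminus\{j_0\}}w_jA_{ij}\in\{a,\,a-w_{j_0}\}\qquad\text{for all }i .
$$
For nonzero $x,y\in\mathbb F_\ell$, the set $\{0,x,y,x+y\}$ has at least three elements. So for independent $\mathrm{Ber}(p)$ entries, each row violates this condition with probability at least $\lambda^2$. By (1.2), the fixed pair $(w,a)$ contributes at most $e^{O(r\log n)}(1-\lambda^2)^n/N$. There are $e^{O(r\log n)}$ such pairs, and $r\log n=o(n)$. ∎

### 2.3 Resampling a block

**Lemma 2.5 (Typical blocks).** *For fixed $k$ and $\eta$ there is a constant $C_0$ with the following property. With probability at least $1-N^{-2}$, there is a set $B$ of at most $C_0$ rows such that any $k$ rows outside $B$ form an $\eta$-typical block.*

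*Proof.* By Lemma 2.3(b), (1.2) and Hoeffding's inequality, the probability that $A$ contains $j$ disjoint atypical blocks is at most $n^{O(jk)}e^{-2j\eta^2n}$. This is below $N^{-2}$ for a large constant $j$. Take $B$ to be the union of a maximal family of disjoint atypical blocks. ∎

**Proposition 2.6 (Conditional singularity bound).** *For every $\gamma>0$ there is $k\ge3$ such that the following holds for $m\in\{1,2\}$. For each set $I$ of $k$ rows, let $\mathcal F_I$ be an event of probability at most $\tau$ that is determined by the rows outside $I$. Then*
$$
\mathbb P\Big(\mathcal G\cap\{\operatorname{rank}A\le n-m\}\cap\bigcap_I\mathcal F_I\Big)\le\tau e^{\gamma n}N^{-m}+2N^{-2}.
$$

*Proof.* Choose $k$ with $\log(k+1)/(k-1)\le\gamma/8$, and apply Theorem 1.3 with some $\varepsilon\le\gamma/8$. By (1.1), $Q\ge Ne^{-\gamma n/4}/\ell$. At a cost of $2N^{-2}$, assume the conclusions of Theorem 1.3 and Lemma 2.5. Suppose also that $\mathcal G$ holds and that $\operatorname{rank}A\le n-m$.

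The integer left kernel is a saturated lattice, so it contains vectors $u^1,\dots,u^m$ that are independent modulo $\ell$. By $\mathcal G$, no nontrivial combination of them modulo $\ell$ is constant outside $B$. Hence there is a set $I$ of $k$ rows, disjoint from $B$, on which $\mathbf 1,u^1,\dots,u^m$ are independent modulo $\ell$. The block $R$ formed by these rows is typical.

Let $V$ be the kernel of $A$ modulo $Q$. It contains the reduction $v^0$ of a primitive integer kernel vector, and $v^0$ is $2r$-spread. For every $v$, at least one of $v$ and $v+v^0$ is therefore spread. So at least half of the elements of $V$ are generic.

Define
$$
W=\{v\in(\mathbb Z/Q)^n:\ \langle v,\mathbf 1\rangle=0\text{ and }\langle R_i,v\rangle=0\text{ for all }i\notin I\}.
$$
Since $\langle Av,\mathbf 1\rangle=d\langle v,\mathbf 1\rangle$ and $\ell\nmid d$, we have $V\subseteq W$. For $v\in W$, the vector $Av$ is supported on $I$ and is orthogonal to $\mathbf 1,u^1,\dots,u^m$. It thus takes at most $Q^{k-1-m}$ values, so $|V|\ge Q^{-(k-1-m)}|W|$. We have shown that, for some $I$,
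$$
\mathbf 1_{\{R\text{ typical}\}}\cdot\#\{v\in W:\ v\text{ is generic and }Rv\equiv0\}\ge\tfrac12Q^{-(k-1-m)}|W|. \tag{2.2}
$$

Now fix $I$ and condition on the rows outside $I$. These determine $W$ and $\mathcal F_I$. By Definition 1.2, the left side of (2.2) has conditional expectation at most $e^{2\varepsilon n}Q^{-(k-1)}|W|$. So (2.2) has conditional probability at most $2e^{2\varepsilon n}Q^{-m}$. Summing over $I$ gives the bound $2n^k\tau e^{2\varepsilon n}Q^{-m}\le\tau e^{\gamma n}N^{-m}$. ∎

Taking $m=\tau=1$ and using Lemmas 2.3(d) and 2.4 gives the bound $e^{o(n)}/N$ mentioned after Theorem 1.1, for every $\lambda$.

### 2.4 Level sets modulo prime powers

Fix $\beta>0$ and put $\delta=\beta/\log n$. For a set $I$ of rows, let $\mathcal L_I$ be the event that there exist a prime $\varpi$, a power $q\ge\sqrt n$ of $\varpi$, and $w\in\mathbb Z^n$ such that:

- $w\not\equiv0\pmod\varpi$;
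- at least $\delta n$ coordinates of $w$ are divisible by $q$;
- $\langle R_i,w\rangle\bmod q$ is the same for all $i\notin I$.

Write $\mathcal L=\mathcal L_\emptyset$. Then $\mathcal L\subseteq\mathcal L_I$ for every $I$. The next proof combines a Komlós-type exposure argument with the switchings used by Cook [3].

**Lemma 2.7 (No large level sets).** *There is $c_1=c_1(\lambda,\beta)>0$ such that, for every fixed $k$ and all large $n$, we have $\mathbb P(\mathcal L_I)\le e^{-c_1n}$ whenever $|I|=k$.*

*Proof.* Put $\sigma=\lfloor n^{1/3}\rfloor$ and $m=\lceil\delta n\rceil$. For a set $S$ of columns, let $M_S$ consist of these columns and the column $\mathbf 1$, with the rows in $I$ deleted. We first discard two events.

Let $\mathcal A$ be the event that, for some $S$ of size $\sigma$, the columns of $M_S$ are dependent modulo some prime. A dependence over $\mathbb Q$ gives one modulo $2$. If there is none over $\mathbb Q$, the prime divides a nonzero minor and is at most $(\sigma+1)!$. So there are $e^{O(\sigma^2\log n)}=e^{o(n)}$ choices for $S$, the prime and the coefficients. Each choice determines one column of $A$, outside $I$, from the other columns in $S$. By Lemma 2.3(b), $\mathbb P(\mathcal A)\le e^{o(n)}/N$.

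Call a $2\times2$ submatrix *switchable* if it is a permutation matrix. Let $\mathcal B$ be the event that there are $\sigma$ disjoint pairs of columns and $\lfloor m/8\rfloor$ disjoint pairs of rows, such that each row pair forms a switchable submatrix with fewer than $\lambda^4\sigma$ of the column pairs.

For independent $\mathrm{Ber}(p)$ entries, these submatrices are independently switchable, each with probability at least $2\lambda^4$. A given choice of pairs therefore has probability at most $e^{-c\sigma m}$. There are at most $n^n$ choices. By Lemma 2.3(a) and (1.2), conditioning on $\mathcal M_{n,d}$ costs a factor at most $n^{2n}$. Since $\sigma m/(n\log n)\to\infty$, we get $\mathbb P(\mathcal B)\le e^{-n}$.

Suppose now that $\mathcal L_I$ occurs. Let $Z$ be a set of $m$ coordinates of $w$ divisible by $q$. The matrix $M=M_{[n]\setminus Z}$ has $h=n-m+1$ columns, and it has a kernel vector modulo $q$ that is nonzero modulo $\varpi$. If $\operatorname{rank}M<h$, then $M$ has a primitive integer kernel vector, and we replace $\varpi$ by $2$. In either case we may take $q$ to be the least power of $\varpi$ that is at least $\sqrt n$.

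By Nakayama's lemma, some $h$ rows of $M$ generate its row module over the local ring $\mathbb Z_{(\varpi)}$. They form a square matrix $M'$ with the same rank as $M$ and the same kernel modulo $q$. Hence either $\varpi=2$, or $\varpi$ divides the nonzero integer $\det M'$. Let $T$ be the set of the other $m-k-1$ rows of $M$.

Fix $Z$ and $T$, and condition on the rows of $A$ outside $T$. This determines $M'$ and leaves at most $n^2$ possibilities for $\varpi$. For each of them, choose by a fixed rule a kernel vector of $M'$ modulo $q$ that is nonzero modulo $\varpi$, if there is one. On the event being considered, this vector lies in the kernel of $M$. We thus have a fixed $w'$ vanishing on $Z$ and a fixed residue $a$ with
$$
\langle R_i,w'\rangle\equiv a\pmod q\qquad\text{for all }i\in T. \tag{2.3}
$$
Outside $\mathcal A$, more than $\sigma$ coordinates of $w'$ are units. Pair $\sigma$ of them with coordinates in $Z$, and split $T$ into pairs, leaving out at most one row.

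Among the resulting $2\times2$ submatrices, condition on which are switchable, and on all entries of $A$ outside the switchable ones. The orientations of the switchable submatrices are then independent and uniform. Outside $\mathcal B$, at least $m/4$ row pairs contain $\lambda^4\sigma$ or more of them. By Lemma 2.1, the first row of such a pair satisfies (2.3) with probability at most $Cn^{-1/6}$, independently for different pairs. Therefore
$$
\mathbb P(\mathcal L_I\setminus(\mathcal A\cup\mathcal B))\le\binom nm^2n^2\,(Cn^{-1/6})^{m/4}\le e^{-\beta n/24+o(n)}. \qquad∎
$$

### 2.5 Heights of kernel vectors

For a set $I$ of rows, let
$$
\Gamma_I=\{x\in\mathbb Z^n:\ \langle x,\mathbf 1\rangle=0\text{ and }\langle R_i,x\rangle=0\text{ for all }i\notin I\}.
$$
This lattice contains the integer right kernel of $A$. The following statement is deterministic.

**Lemma 2.8 (The shorter kernel vector is almost minimal).** *Let $A\in\mathcal M_{n,d}$ have rank $n-1$. Let $u$ and $v$ be primitive integer left and right kernel vectors, and assume that $\|v\|_\infty\le\|u\|_\infty$. Suppose that $A^{\mathsf T}$ does not satisfy $\mathcal L$, and that $u$ is not constant outside a given set $B$ of at most $C_0$ rows.*

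*Then there is a set $I$ of three rows, disjoint from $B$, such that $\Gamma_I$ has rank at most two and*
$$
\|v\|_\infty\le e^{4\beta n}\min\{\|x\|_\infty:\ x\in\Gamma_I\setminus\{0\}\}. \tag{2.4}
$$

*Proof.* Choose $i,j\notin B$ maximizing $\omega=|u_i-u_j|$, so that $\omega>0$. We first show that $\|u\|_\infty\le Cn\omega$.

The vectors $\mathbf 1$ and $R_b$ ($b\in B$) are linearly independent. Indeed, $\mathbf 1$ is the sum of all rows divided by $d$, so a relation would give a nonzero left kernel vector that is constant outside $B$. Also,
$$
du_i\mathbf 1+\sum_{b\in B}(u_b-u_i)R_b=-\sum_{a\notin B}(u_a-u_i)R_a ,
$$
and the entries on the right have absolute value at most $n\omega$. Apply Cramer's rule to a nonzero minor of order $|B|+1$. It bounds each coefficient on the left by $(C_0+1)!\,n\omega$, which proves the claim.

Let $g_0$ be the greatest common divisor of the differences $u_a-u_i$, $a\in[n]$. Since $u$ is primitive and $\langle u,\mathbf 1\rangle=0$, we have $g_0\mid n$. The vector $w=(u-u_i\mathbf 1)/g_0$ is primitive, and $w^{\mathsf T}A$ is constant. By hypothesis, each prime power $q\ge\sqrt n$ therefore divides fewer than $\delta n$ coordinates of $w$.

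A nonzero vector of cofactors is an integer multiple of $u$, so $0<|w_j|\le n^n$. Choose $l$ uniformly outside $B\cup\{i,j\}$. With $\Lambda$ denoting the von Mangoldt function,
$$
\mathbb E\log\gcd(w_j,w_l)=\sum_{q\mid w_j}\Lambda(q)\,\mathbb P\{q\mid w_l\}\le\sqrt n\log n+2\delta n\log n\le3\beta n .
$$
Fix $l$ with $g:=\gcd(w_j,w_l)\le e^{3\beta n}$, and put $I=\{i,j,l\}$.

Let $x\in\Gamma_I$. The vector $y=Ax$ is supported on $I$ and is orthogonal to $\mathbf 1$ and $u$. Thus
$$
y_i+y_j+y_l=0,\qquad w_jy_j+w_ly_l=0 .
$$
It follows that $y_l$ determines $y$, so $\Gamma_I$ has rank at most two. It also follows that $w_j/g$ divides $y_l$. If $x$ is not a multiple of $v$, then $y_l\neq0$, and
$$
\|x\|_\infty\ge\frac{|y_l|}n\ge\frac{\omega}{n\,g_0\,g}\ge\frac{\|u\|_\infty}{Cn^3e^{3\beta n}}\ge e^{-4\beta n}\|v\|_\infty .
$$
If $x$ is a nonzero multiple of the primitive vector $v$, then $\|x\|_\infty\ge\|v\|_\infty$. This proves (2.4). ∎

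### 2.6 Proof of Theorem 1.1

Take $\lambda=1/6$. The function
$$
\frac{H(p)}{p(1-p)}=-\frac{\log(1-p)}{p}-\frac{\log p}{1-p}
$$
is convex, as one sees from the power series of $-\log(1-p)/p$. On $[1/6,5/6]$ it is therefore at most its value at the endpoints, which is below $3.2441$. Since $3\log3>3.2958$ and $p(1-p)\ge5/36$, (1.1) gives
$$
2\alpha_3\ge H(p)+0.007. \tag{2.5}
$$
Fix $\beta\le10^{-4}$ small enough that Theorem 1.3 applies with $k=3$ and $\varepsilon=\beta$.

We discard the following events, each of which has probability at most $e^{-cn}/N$.

- The event $\mathcal G^c\setminus\mathcal D$, by Lemma 2.4.
- The event that $\mathcal G$ holds and $\operatorname{rank}A\le n-2$. Use Proposition 2.6 with $m=2$, $\tau=1$ and $\gamma=H(1/6)/2$.
- The event that $\mathcal G$ holds, $A$ is singular, and $A$ or $A^{\mathsf T}$ satisfies $\mathcal L$. Use Proposition 2.6 with $m=1$, $\mathcal F_I=\mathcal L_I$ and $\gamma=c_1/2$. This is legitimate because the constant $c_1$ of Lemma 2.7 does not depend on $k$.

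It remains to bound the probability that $\mathcal G$ holds, $A$ has rank $n-1$, and neither $A$ nor $A^{\mathsf T}$ satisfies $\mathcal L$. This event is invariant under transposition. At the cost of a factor $2$, we may thus assume that $\|v\|_\infty\le\|u\|_\infty$.

At a further cost of $2N^{-2}$, assume the conclusions of Theorem 1.3 and Lemma 2.5 for $k=3$ and $\varepsilon=\beta$. By $\mathcal G$, the vectors $u$ and $v$ are spread. So $v$ is generic modulo $Q$, and Lemma 2.8 applies. It gives a triple $I$, whose rows form a typical block $R$, such that $\Gamma_I$ has rank at most two and (2.4) holds.

Fix $I$ and condition on the rows outside $I$. They determine $\Gamma_I$. By a packing argument, a lattice of rank at most two contains at most $(2e^{4\beta n}+1)^2$ vectors satisfying (2.4). For each generic vector $v$ among them, the conditional probability that $R$ is typical and $Rv=0$ is at most
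$$
e^{2\beta n}Q^{-2}\le\ell^2e^{-(2\alpha_3-4\beta)n}.
$$
Summing over these vectors and over $I$ gives at most $e^{-(2\alpha_3-13\beta)n}$. By (2.5) and (1.2), this is at most $e^{-0.005n}/N$.

This proves the first assertion of Theorem 1.1. The second follows from Lemma 2.3(d), since $\mathcal D$ implies singularity. ∎

## 3 Kernel vectors modulo prime powers

We now prove Theorem 1.3. Write $Q=\ell^J$. By (1.1) and (1.2),
$$
Q\le Ne^{-\varepsilon n/2}. \tag{3.1}
$$
Let $q_0=\ell^{j_0}$ be the least power of $\ell$ that is at least $\sqrt n$. We take $\varepsilon\le\alpha_k/2$, so $j_0<J\le n$. Note that $q_0^r=e^{o(n)}$.

For $X$ with law $\mu$, define
$$
\rho_j(v)=\ell^j\,\mathbb P\{\langle X,v\rangle\equiv0\bmod\ell^j\}.
$$
The main step is to show that spread kernel vectors have $\rho_J(v)\le\log^3n$. Section 3.1 bounds the number of vectors for which $\rho_j$ jumps at a given level $j$. Section 3.2 bounds the probability that one of them lies in the kernel. We combine the two estimates in Section 3.3 and pass from single rows to blocks in Section 3.4.

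### 3.1 Long relations

**Lemma 3.1 (Jumps are rare).** *Let $j_0<j\le J$. The proportion of $v\in(\mathbb Z/\ell^j)^n$ with $\rho_j(v)-\rho_{j-1}(v)>1/n$ is at most $e^{O(n)}r^{-n/2}$.*

*Proof.* By Fourier inversion,
$$
\rho_j(v)-\rho_{j-1}(v)=\sum_{t\in(\mathbb Z/\ell^j)^\times}\mathbb E\exp\big(2\pi i\,t\langle X,v\rangle/\ell^j\big).
$$
Let $\mathbf X$ be an $r\times n$ matrix with independent rows of law $\mu$. Raise the last identity to the even power $r$ and average over $v$. The result is $\mathbb EU$, where $U$ is the number of $t\in(\mathbb Z/\ell^j)^r$ whose coordinates are all units and which satisfy $t^{\mathsf T}\mathbf X\equiv0\bmod\ell^j$. Since $n^r=e^{o(n)}$, by Markov's inequality it suffices to prove that $\mathbb EU\le e^{O(n)}r^{-n/2}$.

Write $\mathbf X=PDP'$ in Smith normal form, with $P,P'$ unimodular and diagonal entries $d_1,\dots,d_r$. Let $m$ be the number of $d_i$ divisible by $q_0$. Then
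$$
U\le\prod_i\gcd(d_i,\ell^j)\le q_0^r\,\ell^{jm}.
$$
The $m$ rows of $P^{-1}$ with $q_0\mid d_i$ form a matrix $T$ that has rank $m$ modulo $\ell$ and satisfies $T\mathbf X\equiv0\bmod q_0$. Modulo $\ell$, every solution $t$ lies in the row span of $T$. So if $U>0$, then $m\ge1$ and every column of $T$ contains a unit. After row operations modulo $q_0$, we may assume that $T$ has an $m\times m$ identity submatrix. Some row of $T$ contains at least $r/m$ units.

Fix such a $T$; there are at most $q_0^{mr}$ choices. By (1.2) and Lemma 2.1, applied to each column of $\mathbf X$, the equation given by this row of $T$ holds with probability at most $(n+1)^r(C\sqrt{m/r})^n$. The other $m-1$ equations determine, from the remaining rows, $m-1$ rows of $\mathbf X$ that do not occur in the first equation. This contributes a factor $N^{1-m}$. Using (3.1), we get
$$
\mathbb EU\le\sum_{m\ge1}q_0^{(m+1)r}\ell^{jm}N^{1-m}(n+1)^r\Big(C\sqrt{m/r}\Big)^n
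\le e^{O(n)}r^{-n/2}\sum_{m\ge1}\big(\sqrt m\,e^{-\varepsilon m/4}\big)^n .
$$
The last sum is at most $\big(\sum_m\sqrt m\,e^{-\varepsilon m/4}\big)^n=e^{O(n)}$. ∎

### 3.2 Sums of rows

Conditioning independent rows on their sum costs a factor of about $n^{n/2}$, which cancels the gain in Lemma 3.1. The next lemma recovers part of this loss, using only the number of available rows.

**Lemma 3.2 (Sums from a large set).** *For each $\theta\in(0,1/2)$ there is $c>0$ such that the following holds for all $S\subseteq\{0,1\}^n$ and $y\in\mathbb Z^n$. The number of $n$-tuples from $S$ with sum $y$ is at most $n^{-cn}\max(|S|,e^{\theta n})^n$.*

*Proof.* Enlarging $S$, we may assume that $|S|\ge e^{\theta n}$. Choose $\gamma>0$ such that $[n]$ has at most $e^{\theta n/2}$ subsets of size at most $2\gamma n$. Then choose $\delta\in(0,1/2)$ with $2\delta^\gamma\le e^{-1}$.

Let $Y$ be uniform on $S$, and reveal its coordinates in order. Call position $j$ *free* if the conditional probability that $Y_j=1$, given the earlier coordinates, lies in $[\delta,1-\delta]$. Call it a *surprise* if $Y_j$ differs from its more likely conditional value, with ties broken in a fixed way.

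The set of surprises determines $Y$. So the probability of at most $2\gamma n$ surprises is at most $e^{-\theta n/2}$. The probability of at least $\gamma n$ surprises at positions that are not free is at most $2^n\delta^{\gamma n}\le e^{-n}$. Hence $Y$ has at least $\gamma n$ free positions, except with probability $2e^{-\theta n/2}$.

Take $n$ independent copies of $Y$. Except with probability $e^{-cn^2}$, at least $n/2$ of them have $\gamma n$ or more free positions. In that case at least $\gamma n/4$ positions are each free for at least $\gamma n/4$ copies.

Reveal the copies simultaneously, one position at a time. Whether position $j$ is free for that many copies is known before it is revealed. If it is, Lemma 2.1 with $q\to\infty$ shows that the $j$th coordinates sum to $y_j$ with conditional probability at most $C/\sqrt n$. Taking a union bound over sets of $\lceil\gamma n/4\rceil$ positions, the copies sum to $y$ with probability at most
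$$
e^{-cn^2}+2^n(C/\sqrt n)^{\gamma n/4}. \qquad∎
$$

### 3.3 Anti-concentration for a single row

**Proposition 3.3 (One row).** *Put $L=\log^3n$. With probability at least $1-n^{-cn}$, every spread $v$ with $Av\equiv0\bmod Q$ satisfies $\rho_J(v)\le L$.*

*Proof.* Let $v$ be spread. There are $r/2$ disjoint pairs of coordinates such that the two entries of $v$ in each pair differ modulo $\ell$. Otherwise a maximal family of such pairs would leave more than $n-r$ entries in one residue class.

By (1.2) and Chernoff's inequality, $X$ has exactly one $1$ in at least $\lambda^2r/2$ of these pairs, except with probability $(n+1)e^{-cr}$. Condition on which pairs these are, and on all other coordinates of $X$. The orientations of these pairs are independent and uniform. Lemma 2.1 then gives
$$
\rho_{j_0}(v)\le1+Cq_0/\sqrt r=O(\log^2n).
$$
Consequently, if $\rho_J(v)>L$, there is a first $j\in(j_0,J]$ with $\rho_j(v)-\rho_{j-1}(v)>1/n$. For this $j$ we have $\rho_{j-1}(v)\le\rho_{j_0}(v)+1\le L$.

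Fix $j$ and a vector $v$ modulo $\ell^j$ with these two properties. At most $NL\ell^{1-j}$ possible rows are orthogonal to $v$ modulo $\ell^j$. By (3.1), this bound is at least $e^{\varepsilon n/2}$. The rows of $A$ sum to $d\mathbf 1$, so Lemmas 3.2 and 2.3(a) give
$$
\mathbb P\{Av\equiv0\bmod\ell^j\}\le\frac{n^{-cn}(NL\ell^{1-j})^n}{|\mathcal M_{n,d}|}\le n^{n/2-cn}(\log n)^{O(n)}\ell^{-jn}.
$$
By Lemma 3.1, the number of such $v$ is at most $\ell^{jn}n^{-n/2}(\log n)^{O(n)}$. Summing over $v$ and $j$ gives $n^{-cn}(\log n)^{O(n)}\le n^{-cn/2}$. ∎

### 3.4 Anti-concentration for a block

For a subspace $K\subseteq\mathbb F_\ell^k$, let $\xi_K$ denote the family $(\langle t,\xi\rangle)_{t\in K}$. The next proof is an extremal subspace argument of the kind used for Brascamp–Lieb inequalities [1].

**Lemma 3.4 (Entropy of linear images).** *If $\mathbf 1\in K$, then $\mathrm H(\xi_K\mid|\xi|)\ge(\dim K-1)\alpha_k$.*

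*Proof.* On subspaces containing $\mathbf 1$, put
$$
f(K)=\mathrm H(\xi_K\mid|\xi|)-(\dim K-1)\alpha_k .
$$
The pair $(\xi_K,\xi_{K'})$ determines $\xi_{K+K'}$, and each of its members determines $\xi_{K\cap K'}$. Submodularity of entropy therefore gives
$$
f(K)+f(K')\ge f(K+K')+f(K\cap K').
$$
So the sum $K^*$ of all minimizers of $f$ is again a minimizer. It is invariant under permutations of the coordinates.

If $K^*$ contains a non-constant vector, then subtracting its image under a suitable transposition shows that $K^*$ contains some $e_i-e_j$. It then contains all vectors with sum zero. As $\ell>k$, it follows that $K^*$ is either $\mathbb F_\ell\mathbf 1$ or $\mathbb F_\ell^k$. In both cases $f(K^*)=0$. ∎

**Lemma 3.5 (Most vectors are generic).** *If $\eta$ is small enough in terms of $k$ and $\varepsilon$, the proportion of non-generic vectors in $(\mathbb Z/Q)^n$ is at most $\exp(-\varepsilon n\log^2n/2)$.*

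*Proof.* Fix $s$ such that $\mathcal R_s$ contains a typical block, and let $R$ be uniform on $\mathcal R_s$. We claim that, for every $K\ni\mathbf 1$,
$$
\mathbb P\{R\text{ is typical, and }t^{\mathsf T}R\bmod\ell\text{ has a prescribed value for each }t\in K\}\le e^{\varepsilon n}Q^{-(\dim K-1)}. \tag{3.2}
$$
Permuting columns of equal sum in a typical block preserves $\mathcal R_s$. For small $\eta$, Stirling's formula therefore gives
$$
|\mathcal R_s|\ge\exp\big(n\,\mathrm H(\xi\mid|\xi|)-\varepsilon n/3\big).
$$
In the event in (3.2), both $|x|$ and $x_K$ are prescribed for each column $x$. There are at most $(n+1)^{2^k}$ possible lists of column frequencies. So the number of blocks in this event is at most
$$
(n+1)^{2^k}\exp\big(n\,\mathrm H(\xi\mid|\xi|,\xi_K)+\varepsilon n/3\big).
$$
By uniform continuity of entropy, the required $\eta$ depends only on $k$ and $\varepsilon$. The two entropies differ by $\mathrm H(\xi_K\mid|\xi|)$. Lemma 3.4 and the bound $Q\le e^{\alpha_kn}$ now give (3.2).

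Let $Y(v)$ be $Q^{k-1}$ times the probability that $R$ is typical and its first $k-1$ rows are orthogonal to $v$ modulo $Q$. Take $h=\lceil\log^2n\rceil$ independent copies $R^1,\dots,R^h$ of $R$, and stack their first $k-1$ rows into a matrix $\mathbf X$. Let $K$ be the left kernel of $\mathbf X$ over $\mathbb F_\ell$. By the Smith normal form, a uniformly random $v$ satisfies $\mathbf Xv\equiv0\bmod Q$ with probability at most $Q^{\dim K-h(k-1)}$. Thus
$$
\mathbb E_vY(v)^h\le\mathbb E\big[\mathbf 1_{\{R^1,\dots,R^h\text{ typical}\}}\,Q^{\dim K}\big].
$$

Fix a possible value of $K\subseteq(\mathbb F_\ell^{k-1})^h$. There are at most $\ell^{(hk)^2}=e^{o(n)}$ choices. Let $K_a$ consist of the $a$th components of those vectors in $K$ whose later components vanish. Then $\sum_a\dim K_a=\dim K$. Regard $K_a$ as a subspace of $\mathbb F_\ell^k$ by appending a zero coordinate, so that $\mathbf 1\notin K_a$.

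If $K$ annihilates $\mathbf X$, then the blocks $R^1,\dots,R^{a-1}$ prescribe $t^{\mathsf T}R^a$ for all $t\in K_a+\mathbb F_\ell\mathbf 1$. Apply (3.2) for $a=1,\dots,h$ in turn. It shows that this value of $K$ contributes at most $e^{\varepsilon nh}$ to the expectation above. By Markov's inequality,
$$
\mathbb P_v\{Y(v)>e^{2\varepsilon n}\}\le e^{-\varepsilon nh+o(n)}.
$$
A union bound over the at most $(k+1)^n$ choices of $s$ completes the proof. ∎

*Proof of Theorem 1.3.* By Proposition 3.3, it suffices to exclude non-generic kernel vectors $v$ with $\rho_J(v)\le L$. For each such $v$, Lemma 2.3(a) gives
$$
\mathbb P\{Av\equiv0\bmod Q\}\le\frac{(NL/Q)^n}{|\mathcal M_{n,d}|}\le n^nQ^{-n}.
$$
By Lemma 3.5, these probabilities sum to at most $n^n\exp(-\varepsilon n\log^2n/2)\le n^{-n}$. ∎

## 4 Concluding remarks

### 4.1 Other densities

The proof of Theorem 1.1 works on any compact set of densities on which $3p(1-p)\log3>H(p)$. This inequality holds for $0.155\le p\le0.845$ and fails for $p$ close to $0$ or $1$. We believe that the restriction comes only from the method.

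**Conjecture 4.1.** *The conclusion of Theorem 1.1 holds for $\lambda n\le d\le(1-\lambda)n$, for every fixed $\lambda>0$, with $c$ depending on $\lambda$.*

By Theorem 1.3, it would suffice to determine a kernel vector, up to $e^{o(n)}$ possibilities, from all but $k$ rows for a large constant $k$. When the left and right kernel vectors have comparable heights, our argument does this only for $k=3$.

### 4.2 The smallest singular value

Our proof is arithmetic and gives no information about matrices that are only close to singular. It is natural to ask whether Theorem 1.1 can be combined with the estimates in [8, 20] for the smallest singular value $s_n$.

**Question 4.2.** *In the range of Theorem 1.1, is it true that*
$$
\mathbb P\{s_n(A)\le\varepsilon/\sqrt n\}\le C\varepsilon+(1+o(1))\,\mathbb P(\mathcal D)\qquad\text{for all }\varepsilon\ge0\,?
$$
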